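\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{Theorem}{Theorem}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{notation}{Notation}
\newcommand{\RV}{\mathcal{V}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Volume rigidity for the anti-de Sitter soliton}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp lower bound for the Euclidean action of asymptotically hyperbolic manifolds whose conformal infinity is a flat torus. Namely, let $4\le n\le 7$, and consider $n$-dimensional fillings with scalar curvature at least $-n(n-1)$ over which $n-3$ independent degree one cohomology classes of the torus extend. Among them, the renormalized volume is minimized precisely by the anti-de Sitter solitons that contract a shortest closed geodesic. One dimension lower, we deduce a bound for the mass that contains the Horowitz--Myers inequality and allows horizons of any topology.
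\end{abstract}
\maketitle

\section{Introduction}

The positive mass theorem identifies the ground state of gravity with a given geometry at infinity. For asymptotically hyperbolic manifolds with spherical infinity, it was proven by X.~Wang~\cite{Wang} and by P.~Chru\'sciel and M.~Herzlich~\cite{CH} in the spin case; see \cite{ACG,CD,HKLZ} for the general case. L.-H.~Huang, H.~C.~Jang, and D.~Martin~\cite{HJM} showed by a variational argument that hyperbolic space is the only ground state. Now suppose that infinity is a flat torus $(T,\sigma)$, so that a $d$-dimensional metric has the expansion
\begin{equation}\label{eq:mass-expansion}
 g=z^{-2}\big(dz^2+\sigma+z^{d}\kappa+O(z^{d+1})\big),\qquad\mbox{with mass}\quad \mathfrak m=\frac{d}{|T|}\int_T\tr_\sigma\kappa\,d\mu_\sigma .
\end{equation}
G.~Horowitz and R.~Myers~\cite{HM} conjectured that the ground state is then a metric of negative mass. S.~Brendle and P.-K.~Hung confirmed this, and they treated the equality case in \cite{BH2}.

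\begin{Theorem}[\cite{BH}]\label{thm:BH}
Let $3\le d\le 7$, and let $(M,g)$ be a complete oriented $d$-manifold with one end, of the form \eqref{eq:mass-expansion}, and with $R_g\ge -d(d-1)$. Suppose that the projection $T\cong S^1\times T^{d-2}\to T^{d-2}$ extends to $M$. Then $\mathfrak m\ge -\big(\frac{4\pi}{d\ell}\big)^d$, where $\ell$ is the least length of a closed geodesic that winds around the first factor.
\end{Theorem}

At positive temperature, the role of the mass is taken by the Euclidean action. In the asymptotically flat setting, positivity of the action reduces to a positive mass theorem~\cite{GHP,SY-action}. With a negative cosmological constant, the action is a different invariant, the \emph{renormalized volume} $\RV(g)$ \cite{Graham}. Since the work of S.~Hawking and D.~Page~\cite{HP}, free energies have been computed by comparing $\RV$ among a few explicit Einstein fillings of the given conformal boundary \cite{Witten,SSW}. For a flat torus these are the \emph{anti-de Sitter solitons}, also called toral or Euclidean planar black holes (Example~\ref{ex:soliton}). The computation presumes that no other filling has smaller action.

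M.~Dahl, K.~Kr\"oncke, and S.~McCormick~\cite{DKM} studied the corresponding minimization problem under the bound $R_g\ge-n(n-1)$. They showed that linearly stable, integrable Einstein metrics are local minimizers. Global results are known in dimension three, where the models are hyperbolic \cite{BC,DKM,KOP,McCormick}.

Our main result is a global theorem for the solitons in higher dimensions. These metrics are not hyperbolic, and for $n\ge5$ they have some positive sectional curvature. The asymptotic conditions are given in Definition~\ref{def:admissible}. They hold for every oriented conformally compact Einstein metric whose conformal infinity is a flat torus.

\begin{Theorem}\label{thm:main}
Let $4\le n\le 7$, and let $(X,g)$ be an admissible $n$-manifold with one end, conformal infinity $(T,\sigma)$, and $R_g\ge -n(n-1)$. Suppose that the image of $H^1(X;\mathbb R)\to H^1(T;\mathbb R)$ has dimension at least $n-3$. Let $\ell\in(0,\infty]$ be the least length of a closed geodesic of $T$ that is contractible in $X$. Then
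\begin{equation}\label{eq:main}
 \RV(g)\ \ge\ -\frac{|T|}{2(n-1)}\left(\frac{4\pi}{(n-1)\ell}\right)^{n-1},
\end{equation}
and equality holds if and only if $(X,g)$ is an anti-de Sitter soliton.
\end{Theorem}

No symmetry or spin structure is assumed. For $n=4$, the topological hypothesis only asks that some circle of $T^3$ be nonzero in $H_1(X;\mathbb R)$. Since $\ell$ is at least the systole of $T$, the solitons that contract a shortest closed geodesic have the least action among all these fillings, whatever their topology. To our knowledge, this is new even for Einstein metrics on $\mathbb R^2\times T^{n-2}$.

Applying Theorem~\ref{thm:main} to metrics with a circle symmetry, we obtain the following bound for the mass.

\begin{Theorem}\label{thm:mass}
Let $3\le d\le 6$, and let $(M,g)$ be a connected, oriented, conformally compact, asymptotically hyperbolic $d$-manifold with $R_g\ge-d(d-1)$. Suppose that one of its ends has the form \eqref{eq:mass-expansion}, and that the image of $H^1(M;\mathbb R)\to H^1(T;\mathbb R)$ has dimension at least $d-2$. Let $\ell\in(0,\infty]$ be the least length of a closed geodesic of $T$ that is contractible in $M$. Let $A$ be the infimum of the areas of closed hypersurfaces separating this end from the others, with $A=0$ if there are no others. Then
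\[
 \mathfrak m\ \ge\ d\,r\,\frac{A}{|T|}-r^d\qquad\mbox{for every positive } r\ge \frac{4\pi}{d\ell}.
\]
\end{Theorem}

The topological hypothesis is automatic for $d=3$. The case $A=0$ recovers Theorem~\ref{thm:BH} for $d\le6$. Once $A/|T|\ge(4\pi/d\ell)^{d-1}$, the best choice of $r$ gives $\mathfrak m\ge(d-1)(A/|T|)^{d/(d-1)}$. This is the Penrose bound for flat horizons (compare \cite{CS,dLG,GWWX,AHK}), here with no condition on the topology of the horizon.

The main new tool is a symmetrization that decreases neither the scalar curvature nor $-\RV$. We state it for warped products $Y^m\times T^{n-m}$, which we call $m$-reduced (Definition~\ref{def:reduced}). Every admissible manifold is $n$-reduced.

\begin{Theorem}\label{thm:symmetrization}
Let $(X,g)$ be $m$-reduced with base $Y$, where $3\le m\le7$, and let $\alpha\in H^1(Y;\mathbb Z)$ be nonzero on every end. For almost every $c\in[0,1]$ there are an immersed hypersurface $\Sigma_c$ of $Y$ and a function $\varphi_c>0$ on $\Sigma_c$ such that
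\[
 X_c=(\Sigma_c\times T^{n-m})\times S^1,\qquad g_c=g|_{\Sigma_c\times T^{n-m}}+\varphi_c^2\,d\theta^2
\]
is $(m-1)$-reduced and the following holds:
\begin{enumerate}
\item $R_{g_c}=R_g+|\mathrm{II}|^2$, where $\mathrm{II}$ is the second fundamental form of $\Sigma_c\times T^{n-m}$.
\item $\Sigma_c$ is asymptotic to the level set $\{u=c\}$ of an affine map $u:\partial_\infty Y\to\mathbb R/\mathbb Z$ representing $\alpha$, and $|\partial_\infty X_c|=|\partial_\infty X|$.
\item There is an integrable function $G$ with $\RV(g_c)\le G(c)$ and $\int_0^1G(c)\,dc\le\RV(g)$.
\end{enumerate}
\end{Theorem}

Warping a stable minimal hypersurface with a circle is classical \cite{SY,FCS,GL}, and a descent of this kind to a surface is the basis of \cite{BH}. A single hypersurface, however, does not detect the ambient volume. We use a whole family of minimizers and warp by the normal speed of the family. The volumes of the warped products then add up to at most the volume of $X$. Averaging over the level sets of a circle-valued map is also central to the work of D.~Stern~\cite{Stern}.

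Theorem~\ref{thm:symmetrization} is proven in Section~\ref{sec:symmetrization}. In Section~\ref{sec:main} we iterate it down to a surface, where \eqref{eq:main} follows from the Fiala--Hartman inequality in a conformal metric. For rigidity, we follow the idea of \cite{HJM} that equality makes $g$ a critical point. Section~\ref{sec:mass} derives Theorem~\ref{thm:mass} with the help of a free boundary problem.

The bound $n\le7$ is used only for the regularity of minimizing hypersurfaces. Our method needs the cohomological hypothesis, and it does not settle the original problem of Hawking and Page, in which the boundary is $S^1\times S^{n-2}$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Admissible manifolds and renormalized volume}
Let $n\ge4$ and fix $s\in(n-1,n)$. Given a flat $(n-1)$-torus $(T,\sigma)$, the metric $b=z^{-2}(dz^2+\sigma)$ on $(0,z_0)\times T$ is hyperbolic.

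\begin{notation}
A function or tensor is $O(z^q)$ if it and each of its $b$-covariant derivatives have $b$-norm bounded by a constant times $z^q$.
\end{notation}

\begin{definition}\label{def:admissible}
A complete oriented $n$-manifold $(X,g)$, without boundary or compact components, is \emph{admissible} if the complement of a compact set is a finite union of ends $(0,z_0)\times T$ on which
\begin{equation}\label{eq:expansion}
 g=z^{-2}\big(dz^2+\sigma+z^{n-1}\kappa\big)+O(z^s).
\end{equation}
Here $\kappa$ is a smooth symmetric tensor on $T$ with $\tr_\sigma\kappa=0$. The union of the tori is denoted by $\partial_\infty X$, and $\{z\ge\epsilon\}$ is understood to include the compact set. The \emph{renormalized volume} is
\[
 \RV(g)=\lim_{\epsilon\to0}\Big(\mathrm{Vol}_g\{z\ge\epsilon\}-\frac{|\partial_\infty X|}{n-1}\,\epsilon^{1-n}\Big).
\]
\end{definition}

The limit exists because $d\mu_g=z^{-n}(1+O(z^s))\,dz\,d\mu_\sigma$. It does not change if $(z,\sigma)$ is replaced on an end by $(\lambda z,\lambda^2\sigma)$ for a constant $\lambda>0$. For Einstein metrics, \eqref{eq:expansion} is the Fefferman--Graham expansion \cite{Graham,CDLS}. By direct computation, $R_g+n(n-1)=O(z^s)$, and the curvature tensor satisfies
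\begin{equation}\label{eq:curvature}
 \mathrm{Rm}(z\partial_z,zE,zE',z\partial_z)=-g(zE,zE')-\tfrac{(n-1)(n-3)}{2}\,z^{n-1}\kappa(E,E')+O(z^s)
\end{equation}
for constant vector fields $E,E'$ on $T$.

\begin{example}\label{ex:soliton}
Choose a simple closed geodesic of $T$ of length $\ell$, and write $T=(\mathbb R/\ell\mathbb Z\times\mathbb R^{n-2})/\mathbb Z^{n-2}$ with coordinates $(\xi,x)$. Let $r_0=\frac{4\pi}{(n-1)\ell}$. The \emph{anti-de Sitter soliton} is the Einstein metric
\[
 \frac{dr^2}{r^2-r_0^{n-1}r^{3-n}}+\big(r^2-r_0^{n-1}r^{3-n}\big)d\xi^2+r^2|dx|^2,\qquad r\ge r_0,
\]
in which the $\xi$-circle closes smoothly at $r=r_0$. The substitution $r^{n-1}=z^{1-n}\big(1+\frac14(r_0z)^{n-1}\big)^2$ gives \eqref{eq:expansion} with
\begin{equation}\label{eq:soliton-kappa}
 \kappa=r_0^{n-1}\Big(\frac{\sigma}{n-1}-d\xi^2\Big).
\end{equation}
The volume form is $r^{n-2}dr\,d\mu_\sigma$, so $\RV=-r_0^{n-1}|T|/(2(n-1))$. Thus equality holds in \eqref{eq:main}.
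\end{example}

\begin{definition}\label{def:reduced}
An admissible manifold is \emph{$m$-reduced} with base $Y^m$ if $X=Y\times(\mathbb R/\mathbb Z)^{n-m}$ and
\[
 g=g_Y+\varphi_1^2\,d\theta_1^2+\dots+\varphi_{n-m}^2\,d\theta_{n-m}^2
\]
for positive functions $\varphi_i$ on $Y$, and if the charts at infinity are products of charts of $Y$ with the identity. In particular, $\partial_\infty Y$ is a union of flat $(m-1)$-tori.
\end{definition}

\subsection{Conformal deformation}
For $v\ge0$, put $\Psi(v)=(n-1)\big((n-2)v^{\frac{2n}{n-2}}-nv^2+2\big)$. Note that $\Psi(v)\ge c_n(v-1)^2$ for some $c_n>0$. Write $S_g=R_g+n(n-1)$ and
\[
 \mathcal E_g(v)=\int_X\Big(\tfrac{4(n-1)}{n-2}|\nabla v|^2+S_gv^2+\Psi(v)\Big)d\mu_g .
\]
The next lemma is a form of the conformal positive mass theorem of \cite{DKM}.

\begin{lemma}\label{lem:conformal}
Let $(X,g)$ be admissible. There is a unique positive function $v=1+O(z^s)$ such that $\tilde g=v^{4/(n-2)}g$ has scalar curvature $-n(n-1)$, and
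\[
 2(n-1)\RV(g)=2(n-1)\RV(\tilde g)+\mathcal E_g(v).
\]
If $g$ is $m$-reduced, then so is $\tilde g$.
\end{lemma}

\begin{proof}
The equation $-\frac{4(n-1)}{n-2}\Delta v+R_gv=-n(n-1)v^{\frac{n+2}{n-2}}$ has a unique positive solution tending to $1$ at infinity \cite{ACF}. Its linearization at $v=1$ is asymptotic to a multiple of $\Delta-n$, for which $z^s$ is a strict supersolution. Since $S_g=O(z^s)$, the maximum principle and Schauder estimates give $v=1+O(z^s)$. Multiply the equation by $v$ and integrate. There is no boundary term because $s>n-1$, and we find
\[
 \mathcal E_g(v)=2(n-1)\int_X\big(1-v^{\frac{2n}{n-2}}\big)\,d\mu_g .
\]
This is the stated identity. By uniqueness, $v$ is independent of the $\theta_i$ when $g$ is reduced.
\end{proof}

\section{Symmetrization and the renormalized volume}\label{sec:symmetrization}

In this section we prove Theorem~\ref{thm:symmetrization}. Represent $\alpha$ by a smooth map $Y\to\mathbb R/\mathbb Z$ that is affine and independent of $z$ on the ends. Let $\tilde Y\to Y$ be the pull-back of the covering $\mathbb R\to\mathbb R/\mathbb Z$, and let $u:\tilde Y\to\mathbb R$ be the lifted map. The preimage of an end consists of finitely many pieces $(0,z_0)\times T'\times\mathbb R$, with $T'$ a flat torus. On each piece, $u=x/\lambda$, where $x$ is a Euclidean coordinate on the last factor and $\lambda>0$ is a constant.

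Areas and volumes in $Y$ and $\tilde Y$ are measured with the weight $\rho=\varphi_1\cdots\varphi_{n-m}$. We identify a hypersurface $\Sigma$ with $\Sigma\times T^{n-m}$ whenever we refer to its curvature or its Laplacian. With this convention, critical points of the weighted area are minimal hypersurfaces for $g$, of dimension $n-1$.

We begin with a maximum principle. Call $k$ a \emph{height function} if it is the hyperbolic sine of the signed $b$-distance to a totally geodesic hyperplane. Then $\nabla_b^2k=kb$ and $|\nabla k|_b^2=1+k^2$.

\begin{lemma}\label{lem:barrier}
Let $0<\gamma<n-1$. There is $z_1>0$ such that, for every minimal hypersurface $\Sigma$, every height function $k$, and every $\Lambda\ge1$, the function $k-\Lambda z^\gamma$ has no positive local maximum on $\Sigma\cap\{z<z_1\}$.
\end{lemma}

\begin{proof}
We have $\nabla_b^2z^\gamma=z^\gamma\big((\gamma^2+\gamma)z^{-2}dz^2-\gamma b\big)$ and $g-b=O(z^{n-1})$. Let $a=(\gamma+1)(n-1-\gamma)>0$. Taking traces along $\Sigma$ gives, where $k>0$,
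\[
 \Delta_\Sigma k\ge(n-1)k-Cz^{n-1}(1+k),\qquad \Delta_\Sigma z^\gamma\le(n-1-a+Cz^{n-1})z^\gamma .
\]
Hence $\Delta_\Sigma(k-\Lambda z^\gamma)\ge(a-Cz^{n-1})\Lambda z^\gamma-Cz^{n-1}>0$ wherever $k>\Lambda z^\gamma$ and $z$ is small.
\end{proof}

\begin{lemma}\label{lem:family}
There are sets $\Omega_c\subset\tilde Y$, for $c\in\mathbb R$, with the following properties:
\begin{enumerate}
\item $\Omega_c=\bigcap_{t>0}\Omega_{c+t}$, and $\Omega_1\setminus\Omega_0$ is a fundamental domain of $\tilde Y\to Y$ up to a null set.
\item $\partial\Omega_c$ is a smooth area-minimizing boundary. For almost every $c$, its intersection with each set $\{z\ge\epsilon\}$ is compact.
\item There is $z_2>0$ such that $\partial\Omega_c\cap\{z\le z_2\}$ is a graph $x=\lambda c+z\eta_c$ in each piece, with $\eta_c=O(z^{n/2})$ uniformly in $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $\epsilon>0$, let $w_\epsilon$ minimize $\int_{\{z\ge\epsilon\}}\rho\,|du+Dw|$ among $w\in BV_{\mathrm{loc}}(Y)$ that vanish on $\{z<\epsilon\}$. Then $u+w_\epsilon$ is also a minimizer in $\tilde Y$ under compactly supported variations in $\{z\ge\epsilon\}$. Indeed, such a variation embeds in a finite cyclic cover of $Y$, and averaging over the deck group does not increase the convex functional.

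By the coarea formula, almost every sublevel set $\{u+w_\epsilon\le c\}$ minimizes area among sets that agree with $\{u\le c\}$ on $\{z<\epsilon\}$; see \cite{BDG}. Its boundary $\Sigma$ is smooth and minimal in $\{z>\epsilon\}$, because $m\le7$. Since $\{z\ge\epsilon\}$ is strictly mean convex, $\Sigma$ meets $\{z=\epsilon\}$ only along $\{u=c\}$.

Take $\gamma=1$ in Lemma~\ref{lem:barrier}, and fix $r_1<z_1$ smaller than the injectivity radius of $\partial_\infty X$. Let $p_0$ be a point of the lifted conformal boundary at distance at least $r_1$ from $\{u=c\}$. The height function
\[
 k(z,p)=\frac{r_1^2-z^2-|p-p_0|^2}{2r_1z}
\]
is positive only in a half-ball that misses $\{u=c\}$. Lemma~\ref{lem:barrier} therefore gives $k\le z$ on $\Sigma$. Given $(z,p)\in\Sigma$, let $e=\min\{|x-\lambda c|,r_1\}$. We can choose $p_0$ with $|p-p_0|=r_1-e$, and then $k\ge(r_1e-z^2)/(2r_1z)$. Thus $e\le Cz^2$. It follows that
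\begin{equation}\label{eq:w}
 |w_\epsilon|\le Cz^2\qquad\mbox{on }\{z\le z_2\},
\end{equation}
with $C$ and $z_2$ independent of $\epsilon$.

Compare $w_\epsilon$ with the function obtained by setting it equal to zero on $\{z>z_2\}$. This shows that $w_\epsilon$ is bounded in $BV(\{z>z_2\})$, and the same holds for any smaller value of $z_2$. Let $w$ be a subsequential limit in $L^1_{\mathrm{loc}}$. Then $u+w$ has least weighted gradient in $\tilde Y$, and $w$ satisfies \eqref{eq:w}. Define $\Omega_c=\{u+w\le c\}$. Property (1) is clear, and each $\partial\Omega_c$ is area-minimizing and hence smooth. For almost every $c$, the coarea formula shows that $\partial\Omega_c\cap\{z\ge\epsilon\}$ has finite area for all $\epsilon$. These sets are then compact by the monotonicity formula. This proves (2).

By \eqref{eq:w}, $\partial\Omega_c$ lies within hyperbolic distance $Cz$ of $\{u=c\}$. So on unit balls far out in the end, $\Omega_c$ is uniformly close to a half-space. By regularity theory, after decreasing $z_2$, its boundary is a graph $x=\lambda c+z\eta_c$, with $\eta_c$ and its derivatives uniformly small. Now $\pm\eta_c$ is the restriction of the height function $\pm(x-\lambda c)/z$, and it tends to zero at infinity. Lemma~\ref{lem:barrier} with $\gamma=n/2$ yields $|\eta_c|\le Cz^{n/2}$. The mean curvature of $\{u=c\}$ is $O(z^{n-1})$, so Schauder estimates give (3).
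\end{proof}

We next compare nearby leaves. The essential point is that the lower bound below is uniform in $c$.

\begin{lemma}\label{lem:quotient}
For $t>0$, let $\zeta_{c,t}=(\eta_{c+t}-\eta_c)/t$. After decreasing $z_2$, there is a constant $C$, independent of $c$ and $t$, such that
\[
 -Cz^{s-1}\le\zeta_{c,t}\le C\Big(1+\sup_{z=z_2}|\zeta_{c,t}|\Big)z^{s-1}\qquad\mbox{on }\{z\le z_2\}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal H_c(\eta)$ be the mean curvature of the graph $x=\lambda c+z\eta$. For the metric $b$, this operator does not depend on $c$, and its linearization at $\eta=0$ is $-\Delta+(n-1)$. By \eqref{eq:expansion}, the Lie derivative of $g$ along $\partial_x$ is $O(z^{s-1})$. Therefore
\[
 \mathcal H_{c+t}(\eta_{c+t})-\mathcal H_{c+t}(\eta_c)=\mathcal H_c(\eta_c)-\mathcal H_{c+t}(\eta_c)=t\,O(z^{s-1}).
\]
So $P\zeta_{c,t}=O(z^{s-1})$ for a linear operator $P$ whose coefficients converge to those of $\Delta-(n-1)$ as $z\to0$, uniformly in $c$ and $t$. On the hyperplane,
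\[
 \big(\Delta-(n-1)\big)z^{s-1}=-s(n-s)\,z^{s-1}.
\]
Thus $1$ and $z^{s-1}$ are strict supersolutions for $P$ when $z_2$ is small. Moreover, $\zeta_{c,t}\to0$ at infinity, and the inclusion $\Omega_c\subset\Omega_{c+t}$ gives $\zeta_{c,t}\ge-\lambda/z_2$ on $\{z=z_2\}$. Both bounds follow from the maximum principle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:symmetrization}]
Fix a sequence $\epsilon_j\to0$, and let $W_j(c)$ be the volume of $(\Omega_c\setminus\Omega_0)\cap\{z\ge\epsilon_j\}$. This is a nondecreasing function on $[0,1]$, so Lemma~\ref{lem:family}(1) gives
\begin{equation}\label{eq:W}
 \int_0^1W_j'(c)\,dc\le W_j(1)=\mathrm{Vol}_g\{z\ge\epsilon_j\}.
\end{equation}
Consider a value $c$ at which every $W_j$ is differentiable and the compactness in Lemma~\ref{lem:family}(2) holds. Let $\Sigma_c$ be the union of the noncompact components of $\partial\Omega_c$.

As $t\downarrow0$, the boundaries $\partial\Omega_{c+t}$ converge locally smoothly to $\partial\Omega_c$. Over compact subsets of $\Sigma_c$ they are normal graphs of nonnegative functions $f_t$, which solve linear equations converging to the Jacobi equation. Because each $W_j'(c)$ is finite, $f_t/t$ is bounded in $L^1_{\mathrm{loc}}$. By elliptic estimates, a subsequence converges locally smoothly to a function $\varphi_c\ge0$ with
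\begin{equation}\label{eq:Jacobi}
 \Delta\varphi_c+\big(|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu)\big)\varphi_c=0,\qquad \int_{\Sigma_c\cap\{z\ge\epsilon_j\}}\varphi_c\le W_j'(c).
\end{equation}
Along this subsequence, $\zeta_{c,t}$ is bounded on $\{z=z_2\}$. By Lemma~\ref{lem:quotient} and Schauder estimates, it converges to a function $\zeta_c=O(z^{s-1})$. We also have $\zeta_c\ge-Cz^{s-1}$ with $C$ independent of $c$. On the ends,
\begin{equation}\label{eq:lapse}
 \varphi_c=\frac{\lambda+z\zeta_c}{|d(x-z\eta_c)|_g}=\frac{\lambda+z\zeta_c}{z}\Big(1+\tfrac12z^{n-1}\kappa(\partial_x,\partial_x)+O(z^s)\Big).
\end{equation}
In particular, $\varphi_c>0$ on all of $\Sigma_c$ by the strong maximum principle.

Since $\eta_c=O(z^{n/2})$, the induced metric of $\Sigma_c$ agrees with that of $\{u=c\}$ up to $O(z^s)$. Together with \eqref{eq:lapse}, this shows that $g_c$ has an expansion \eqref{eq:expansion}, with $\lambda\,d\theta$ in place of $dx$. Its tensor is
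\begin{equation}\label{eq:kappa-c}
 \kappa_c=\kappa|_{\{u=c\}}+\kappa(\partial_x,\partial_x)\,\lambda^2d\theta^2,
\end{equation}
which is trace-free. So $X_c$ is $(m-1)$-reduced and (2) holds. By \eqref{eq:Jacobi} and the Gauss equation,
\[
 R_{g_c}=R_{\Sigma_c}-2\varphi_c^{-1}\Delta\varphi_c=R_g+|\mathrm{II}|^2,
\]
which is (1).

Finally, let $G_j(c)=W_j'(c)-\frac{|\partial_\infty X|}{n-1}\epsilon_j^{1-n}$ and $G=\liminf_jG_j$. The integral in \eqref{eq:Jacobi} equals $\mathrm{Vol}_{g_c}\{z\ge\epsilon_j\}$, so $\RV(g_c)\le G(c)$. By \eqref{eq:lapse} and the uniform lower bound for $\zeta_c$, the volume density of $g_c$ on $\{z\le z_2\}$ is at least $z^{-n}(1-Cz^s)$, with $C$ independent of $c$. As $s>n-1$, the functions $G_j$ are uniformly bounded below. Fatou's lemma and \eqref{eq:W} now give $\int_0^1G\,dc\le\RV(g)$.
\end{proof}

\section{Volume minimizers and the soliton}\label{sec:main}

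We first treat the case in which the base is a surface.

\begin{proposition}\label{prop:surface}
Let $(X,g)$ be $2$-reduced with connected base $Y$ and $R_g\ge-n(n-1)$. If $Y$ is not a disk, then $\RV(g)>0$. If $Y$ is a disk whose circle at infinity has length $\ell$, then \eqref{eq:main} holds, and equality implies that $\kappa$ is given by \eqref{eq:soliton-kappa}.
\end{proposition}

\begin{proof}
The statement is invariant under rescaling $(z,\sigma)$ on each end, so we may assume that $z^{n-2}\varphi_1\cdots\varphi_{n-2}\to1$. Then $|\partial_\infty X|$ equals the total length $L_0$ of $\partial_\infty Y$. Define
\[
 y=(\varphi_1\cdots\varphi_{n-2})^{-\frac1{n-2}},\qquad h=y^2g_Y .
\]
In this proof, all operators and integrals refer to $h$, and $K$ is its Gauss curvature. The volume form of $g$ pushes forward to $y^{-n}d\mu_h$, and
\begin{equation}\label{eq:scalar2}
 R_g=2Ky^2+2(n-1)y\Delta y-n(n-1)|\nabla y|^2-y^2\sum_i|\nabla\log(y\varphi_i)|^2 .
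\end{equation}

\medskip\noindent{\bf Step 1: Asymptotics.}
Let $\xi$ be arc length on $\partial_\infty Y$, and let $a=\kappa(\partial_\xi,\partial_\xi)$. Since $\kappa$ is trace-free, we have, up to relative errors $O(z^s)$,
\[
 y=z\Big(1+\frac{az^{n-1}}{2(n-2)}\Big),\qquad h=\Big(1+\frac{az^{n-1}}{n-2}\Big)dz^2+\Big(1+\frac{(n-1)az^{n-1}}{n-2}\Big)d\xi^2 .
\]
So $h$ extends to a $C^3$ metric on the compactification of $Y$, with geodesic boundary. Let $t$ be the distance to that boundary, and put $\mu=\frac{(n-1)a}{2n(n-2)}$. In Fermi coordinates,
\begin{equation}\label{eq:fermi}
\begin{gathered}
 h=dt^2+\big(1+n\mu t^{n-1}+o(t^{n-1})\big)^2d\xi^2,\\
 y=t\big(1+\mu t^{n-1}+o(t^{n-1})\big),\qquad z^{1-n}=t^{1-n}+\mu+o(1),
\end{gathered}
\end{equation}
and the first two expansions may be differentiated once in $t$. The third one gives
\begin{equation}\label{eq:volume2}
 2(n-1)\int_{\{t>\epsilon\}}y^{-n}=2(n-1)\RV(g)+2L_0\epsilon^{1-n}+2\int_{\partial_\infty Y}\mu\,d\xi+o(1).
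\end{equation}

\medskip\noindent{\bf Step 2: A comparison function.}
Let $t_*=\max_Yt$. For $q>0$, the solution of
\[
 p'=\sqrt{1-(qp)^{n-1}},\qquad p(0)=0,
\]
first reaches $1/q$ at a time proportional to $1/q$. Choose $q$ so that this time is $t_*$, and let $w=p^{2-n}$. On $(0,t_*]$ we have
\[
 w'\le0,\qquad w'(t_*)=0,\qquad w(t_*)=q^{n-2},\qquad 2w''=(n-1)(n-2)\big(1+p'^2\big)p^{-n}.
\]
Multiplying the inequality $R_g+n(n-1)\ge0$ by $w(t)y^{-2}$ and using \eqref{eq:scalar2}, we get
\[
 0\le2Kw+2(n-1)w\Delta\log y-(n-1)(n-2)w|\nabla\log y|^2+n(n-1)wy^{-2}.
\]
Integrate over $\{t>\epsilon\}$, and integrate the second term by parts. Then apply the inequalities
\begin{equation}\label{eq:young}
 2\nabla\log p\cdot\nabla\log y-|\nabla\log y|^2\le p^{-2}p'^2,\qquad n\,wy^{-2}\le2y^{-n}+(n-2)p^{-n}.
\end{equation}
The result is
\begin{equation}\label{eq:step2}
 2(n-1)\int_{\{t>\epsilon\}}y^{-n}\ \ge\ 2(n-1)w(\epsilon)\int_{\{t=\epsilon\}}\partial_t\log y-2\int_{\{t>\epsilon\}}\big(Kw+w''\big).
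\end{equation}

\medskip\noindent{\bf Step 3: The Gauss--Bonnet theorem.}
Let $L(\tau)$ be the length of $\{t=\tau\}$, and let $\mathcal K(\tau)=\int_{\{t\le\tau\}}K$. The Fiala--Hartman inequality (\cite{Fiala,Hartman}; see \cite[Chapter 4]{SST}) states that
\[
 L'(\tau)\le2\pi\chi(\{t\le\tau\})-\mathcal K(\tau)
\]
on $(0,t_*)$, in the sense of distributions. Each component of $\{t\le\tau\}$ has at least two boundary curves, because $Y$ is connected and $\tau<t_*$. Hence $L'\le-\mathcal K$, with equality near $\tau=0$. Also $\mathcal K(t_*)=2\pi\chi(Y)$. Integrating by parts twice and using $w'\le0$, we obtain
\begin{align*}
 \int_{\{t>\epsilon\}}Kw&=2\pi\chi(Y)w(t_*)+w(\epsilon)L'(\epsilon)-\int_\epsilon^{t_*}w'\mathcal K\,d\tau\\
 &\le2\pi\chi(Y)q^{n-2}+w(\epsilon)L'(\epsilon)-w'(\epsilon)L(\epsilon)-\int_\epsilon^{t_*}w''L\,d\tau .
\end{align*}
By the coarea formula, the right-hand side of \eqref{eq:step2} is therefore at least
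\begin{equation}\label{eq:boundary}
 2(n-1)w(\epsilon)\int_{\{t=\epsilon\}}\partial_t\log y+2w'(\epsilon)L(\epsilon)-2w(\epsilon)L'(\epsilon)-4\pi\chi(Y)q^{n-2}.
\end{equation}
Now $w=t^{2-n}+\frac{n-2}{2n}q^{n-1}t+O(t^n)$. By \eqref{eq:fermi}, the first three terms of \eqref{eq:boundary} are, up to $o(1)$, the integrals in $\xi$ of
\begin{gather*}
 2(n-1)\epsilon^{1-n}+\tfrac{(n-1)(n-2)}{n}q^{n-1}+2(n-1)(2n-1)\mu,\\
 -2(n-2)\epsilon^{1-n}+\tfrac{n-2}{n}q^{n-1}-2n(n-2)\mu,\qquad\mbox{and}\qquad-2n(n-1)\mu .
\end{gather*}
These add up to $2\epsilon^{1-n}+(n-2)q^{n-1}+2\mu$. Comparing with \eqref{eq:volume2}, we conclude that
\begin{equation}\label{eq:free-energy}
 2(n-1)\RV(g)\ \ge\ (n-2)L_0\,q^{n-1}-4\pi\chi(Y)\,q^{n-2}.
\end{equation}

If $Y$ is not a disk, then $\chi(Y)\le0$ and so $\RV(g)>0$. If $Y$ is a disk, then $L_0=\ell$. The right-hand side of \eqref{eq:free-energy} has its unique minimum at $q=r_0=\frac{4\pi}{(n-1)\ell}$, with value $-r_0^{n-1}L_0$. This is \eqref{eq:main}.

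In the case of equality, $q=r_0$, the functions $y\varphi_i$ are constant by \eqref{eq:scalar2}, and $y=p(t)$ by \eqref{eq:young}. Hence $\mu=-r_0^{n-1}/(2n)$, that is, $a=-\frac{n-2}{n-1}r_0^{n-1}$. The other eigenvalues of $\kappa$ are equal to each other. Since $\kappa$ is trace-free, this gives \eqref{eq:soliton-kappa}.
\end{proof}

\begin{proposition}\label{prop:induction}
Let $2\le m\le n\le7$ and $\ell\in(0,\infty]$. Let $(X,g)$ be $m$-reduced with base $Y$ and $R_g\ge-n(n-1)$. Suppose the following holds:
\begin{itemize}
\item[(a)] Every closed geodesic of $\partial_\infty Y$ that is contractible in $Y$ has length at least $\ell$.
\item[(b)] If $m\ge4$, there are $m-3$ classes in $H^1(Y;\mathbb Z)$ that are linearly independent on each end.
\end{itemize}
Then \eqref{eq:main} holds with $|\partial_\infty X|$ in place of $|T|$. In the case of equality, $\ell<\infty$ and $R_g=-n(n-1)$, and on each end $\kappa$ is given by \eqref{eq:soliton-kappa} for a closed geodesic of length $\ell$.
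\end{proposition}

\begin{proof}
Once the inequality is known for a given $m$, equality forces $R_g=-n(n-1)$. Indeed, applying the inequality to the metric $\tilde g$ of Lemma~\ref{lem:conformal} gives $\mathcal E_g(v)\le0$. Since $S_g\ge0$, this implies $v=1$ and $S_g=0$.

We prove the other assertions by induction on $m$. For $m=2$, apply Proposition~\ref{prop:surface} to each component. Let $m\ge3$. If $m\ge4$, let $\alpha$ be the first class in (b). If $m=3$, recall that the intersection form of $\partial_\infty Y$ vanishes on the kernel of $H_1(\partial_\infty Y;\mathbb Q)\to H_1(Y;\mathbb Q)$. So the restriction of $H^1(Y;\mathbb Q)$ to each boundary torus is nonzero, and a generic integral class $\alpha$ is nonzero on all of them.

Apply Theorem~\ref{thm:symmetrization}. The manifolds $X_c$ satisfy $R_{g_c}\ge-n(n-1)$. They satisfy (a), because $\partial_\infty\Sigma_c$ is totally geodesic in $\partial_\infty Y$. They satisfy (b), because the remaining classes stay independent on the subtori $\{u=c\}$. By the inductive hypothesis, $G(c)\ge\RV(g_c)$ is at least the right-hand side of \eqref{eq:main} for almost every $c$. Integrating in $c$ proves the inequality.

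If equality holds for $g$, then it holds for almost every $g_c$. Hence $\ell<\infty$ and $R_{g_c}=-n(n-1)$, so $\mathrm{II}=0$. The Codazzi equation and \eqref{eq:curvature}, with $n\ge4$, show that $\kappa(\partial_x,E)=0$ along $\{u=c\}$ for every tangent vector $E$. By \eqref{eq:kappa-c} and the inductive hypothesis, $\kappa$ has the form \eqref{eq:soliton-kappa} at almost every point of $\partial_\infty X$. There are only finitely many such tensors, and $\kappa$ is continuous. So it is constant on each end.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequality is the case $m=n$ of Proposition~\ref{prop:induction}, and the solitons attain equality by Example~\ref{ex:soliton}.

Suppose that equality holds. Then $S_g=0$, and $\kappa$ is given by \eqref{eq:soliton-kappa}. Let $k$ be a compactly supported symmetric tensor, and set $g_t=g+tk$. The function $S_{g_t}$ has compact support and is bounded by $C|t|$. Since $\Psi(v)\ge c_n(v-1)^2$, for small $t$ and every $v>0$ we have
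\[
 \mathcal E_{g_t}(v)\ge\int_XS_{g_t}\,d\mu_{g_t}-Ct^2 .
\]
By Lemma~\ref{lem:conformal} and \eqref{eq:main}, applied to the conformal deformation of $g_t$,
\[
 2(n-1)\big(\RV(g_t)-\RV(g)\big)-\int_XS_{g_t}\,d\mu_{g_t}\ge-Ct^2 .
\]
The left-hand side vanishes at $t=0$, and its derivative there is $\int_X\langle\mathrm{Ric}_g+(n-1)g,k\rangle\,d\mu_g$. As $k$ is arbitrary, $g$ is Einstein.

By \cite{CDLS}, $g$ has a Fefferman--Graham expansion. Its coefficient of order $n-1$ is $\kappa$, as one reads off from \eqref{eq:curvature}. Two conformally compact Einstein metrics with the same boundary metric and the same such coefficient are isometric near infinity \cite{Biquard}. So an open subset of $X$ is isometric to an open subset of the soliton on $\mathbb R^2\times\mathbb R^{n-2}$. Both metrics are complete and real analytic, so that soliton is the universal cover of $X$. Since the conformal infinity of $X$ is a torus, the deck group acts on $\mathbb R/\ell\mathbb Z\times\mathbb R^{n-2}$ by translations. Thus $X$ is one of the manifolds of Example~\ref{ex:soliton}.
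\end{proof}

\section{Mass and horizon area}\label{sec:mass}

Let $(M,g)$ be as in Theorem~\ref{thm:mass}, and put $n=d+1$. If $V>0$ satisfies $\Delta V=d\cdot V$, then $g+V^2d\theta^2$ has scalar curvature $R_g-2d\ge-n(n-1)$. For the circle to close up without a cone angle, $|\nabla V|$ must be constant along $\{V=0\}$. We arrange this by letting that set be a free boundary.

We use the following results of H.~Alt and L.~Caffarelli~\cite{AC}. Their proofs are local, and they apply with a smooth metric and a lower order term. Let $k>0$, let $V\ge0$ be a local minimizer of
\begin{equation}\label{eq:AC}
 \int\big(|\nabla V|^2+d\cdot V^2+k^2\mathbf 1_{\{V>0\}}\big)\,d\mu_g,
\end{equation}
and set $\Omega=\{V>0\}$. Then:
\begin{itemize}
\item $V$ is locally Lipschitz, and $\limsup|\nabla V|\le k$ at $\partial\Omega$.
\item $\Omega$ and its complement have uniformly positive density at points of $\partial\Omega$.
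\item $\Omega$ has locally finite perimeter, and $\Delta V-d\cdot V$ is $k$ times its perimeter measure.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
Let $k=rd/2$, so that $2\pi/k\le\ell$. Write $\tau=\tr_\sigma\kappa$, and let $E$ be the distinguished end.

\medskip\noindent{\bf Step 1: The potential.}
The operator $\Delta-d$ is an isomorphism between the H\"older spaces of weight $s-1\in(-1,d)$ \cite{Lee}. So there is $f>0$ with $\Delta f=d\cdot f$ that decays like $z^{s-1}$ on the other ends and satisfies
\begin{equation}\label{eq:f}
 f=z^{-1}\big(1-\tfrac12\tau z^d+O(z^s)\big)\qquad\mbox{on }E.
\end{equation}
Among $V\ge0$ with $V-f\in H^1(M)$, minimize
\[
 \int_M\Big(|\nabla(V-f)|^2+d\cdot(V-f)^2+k^2\big(\mathbf 1_{\{V>0\}}-\mathbf 1_E\big)\Big)d\mu_g .
\]
This functional is coercive and lower semicontinuous, because $(V-f)^2=f^2$ on $\{V=0\}$ and $f\to\infty$ along $E$. The minimizer $V$ is a local minimizer of \eqref{eq:AC}, and $\Omega$ differs from $E$ by a set of finite volume. By the density estimates, they coincide outside a compact set. Hence $|\partial\Omega|\ge A$. By the maximum principle, $V$ also has the expansion \eqref{eq:f}. The divergence theorem then gives
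\begin{equation}\label{eq:V}
 \lim_{\epsilon\to0}\Big(\int_{M\setminus(E\cap\{z<\epsilon\})}V\,d\mu_g-\frac{|T|}{d}\epsilon^{-d}\Big)=\frac12\int_T\tau\,d\mu_\sigma-\frac kd|\partial\Omega|\le\frac{\mathfrak m|T|-2kA}{2d}.
\end{equation}

The free boundary may be singular. So let $\delta>0$ be a small regular value of $V/f$, and put $U=(V-\delta f)/(1-\delta)$ on $\Omega'=\{V>\delta f\}$. Then $\Omega'$ has smooth compact boundary, and it is connected by the maximum principle. The function $U$ solves $\Delta U=d\cdot U$ and has the expansion \eqref{eq:f}. On $\partial\Omega'$ we have $0<|\nabla U|\le k'$, where $k'\ge k$ and $k'\to k$ as $\delta\to0$. Since $V-f$ is integrable, the left-hand side of \eqref{eq:V} computed for $U$ converges to the one for $V$.

\medskip\noindent{\bf Step 2: Closing the circle.}
Let $\beta=2\pi/k'\le\ell$. Form $X$ from $\overline{\Omega'}\times\mathbb R/\beta\mathbb Z$ by collapsing the circles over $\partial\Omega'$. The metric $g+U^2d\theta^2$ has an expansion \eqref{eq:expansion} by \eqref{eq:f}, and its cone angles are at most $2\pi$. We smooth it explicitly; compare \cite{LM}.

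Write $g=d\varrho^2+\gamma_\varrho$ on a collar $\{\varrho\le\varrho_0\}$ of $\partial\Omega'$, so that $U=a\varrho+O(\varrho^2)$ with $0<a\le k'$. Let $\chi$ be a cutoff function equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Let $j$ be smooth and concave, equal to the identity on $[0,\frac14]$, and constant on $[1,\infty)$. Define
\begin{align*}
 g_\epsilon&=g+\chi(\varrho/\epsilon)(\gamma_0-\gamma_\varrho),\\
 U_\epsilon&=U+\chi(\varrho/\epsilon)(a\varrho-U)+(k'-a)\,\epsilon\,j(\varrho/\epsilon)\,\chi(\varrho/\varrho_0).
\end{align*}
For $\varrho\le\epsilon/4$ we have $g_\epsilon=d\varrho^2+\gamma_0$ and $U_\epsilon=k'\varrho$. So the metrics $\hat g_\epsilon=g_\epsilon+U_\epsilon^2d\theta^2$ are smooth and admissible on $X$, and they are uniformly equivalent as $\epsilon\to0$.

For $\varrho\le\epsilon$, we have $|R_{g_\epsilon}|\le C/\epsilon$ and $\Delta U_\epsilon\le C$, because the only unbounded term in $\Delta U_\epsilon$ is $(k'-a)j''/\epsilon\le0$. For $\epsilon\le\varrho\le\varrho_0$, the difference $U_\epsilon-U$ has $C^2$ norm at most $C\epsilon$. It follows that
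\[
 S_{\hat g_\epsilon}\ge-C\epsilon^{1/2}\varrho^{-3/2}\quad\mbox{on }\{\varrho\le\varrho_0\},\qquad S_{\hat g_\epsilon}\ge0\quad\mbox{elsewhere}.
\]
The axis $\{\varrho=0\}$ has codimension two, so $\int\varrho^{-3/2}v^2\le C\int(|\nabla v|^2+v^2)$ over $\{\varrho\le\varrho_0\}\subset X$. Therefore $\mathcal E_{\hat g_\epsilon}(v)\ge-C\epsilon^{1/2}$ for every $v>0$. By Lemma~\ref{lem:conformal}, $X$ carries an admissible metric of scalar curvature $-n(n-1)$ whose renormalized volume is at most $\RV(\hat g_\epsilon)+C\epsilon^{1/2}$.

\medskip\noindent{\bf Step 3: Conclusion.}
The conformal infinity of $X$ is $T\times\mathbb R/\beta\mathbb Z$. Pulling back by the projection $X\to M$ provides $d-2=n-3$ classes that are independent on it. The same projection shows that a closed geodesic contractible in $X$ has length at least $\min\{\ell,\beta\}=\beta$. Apply Theorem~\ref{thm:main}, divide by $\beta$, and let $\epsilon\to0$ and then $\delta\to0$. By \eqref{eq:V},
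\[
 \frac{\mathfrak m|T|-2kA}{2d}\ge-\frac{|T|}{2d}\Big(\frac{2k}{d}\Big)^d .
\]
Since $2k=rd$, this is the desired inequality.
\end{proof}

\end{document}
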